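\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Szeg\H{o}'s Theorem and Discrete Factors of Bernoulli Shifts}
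\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Backhausz and Vir\'ag showed that every finite measure which is absolutely continuous with respect to the Kesten--McKay measure is the spectral measure of a factor of iid on the regular tree. We show that discrete factors are much more rigid. If a nonconstant factor of iid has finite variance and its marginal has finite Shannon entropy, then its spectral density is positive almost everywhere and has an integrable logarithm. In particular, no nonconstant factor of iid point process on a regular tree is stealthy. We also prove an Atiyah-type theorem for a class of groups containing free groups, orientable surface groups and right-angled Artin groups: the translates of finitely many integer-valued $L^{2}$ functions on a Bernoulli shift span, after centering, a space of integer von Neumann dimension. The proof computes in two ways the entropy of a sum of many independent copies of the process. Finally, we show that positivity of the Fuglede--Kadison determinant is exactly the condition for a covariance to dominate, over every sofic approximation and up to a constant, that of a three-valued process of positive entropy.
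\end{abstract}

\tableofcontents

\section{Introduction}

We study how the values taken by a factor of a Bernoulli shift constrain its covariances. The model case is the $d$-regular tree $T_{d}$, $d\geq 3$, with root $o$ and adjacency operator $A$. A \emph{factor of iid} on $T_{d}$ is a real-valued process $X=(X_{x})_{x\in T_{d}}$ obtained by applying a measurable $\Aut(T_{d})$-equivariant map to independent, identically distributed labels on the vertices. If $X_{o}$ has finite variance, the \emph{spectral measure} $\mu_{X}$ is the measure on $[-d,d]$ determined by
\[\int t^{k}\,d\mu_{X}(t)=\Cov(X_{o},(A^{k}X)_{o}),\qquad k\geq 0.\]
For independent variables of variance one this is the Kesten--McKay measure
\[d\nu(t)=\frac{d}{2\pi}\,\frac{\sqrt{4(d-1)-t^{2}}}{d^{2}-t^{2}}\,dt,\qquad |t|\leq 2\sqrt{d-1}.\]
Backhausz--Vir\'ag proved in \cite{BV} that the spectral measures of factors of iid are precisely the finite measures $w\,d\nu$ with $w\geq 0$. The processes they use to realize these measures are Gaussian. On the other hand, the factors that arise from independent sets, spin systems and point processes take values in a discrete set. Let us call a random variable \emph{discrete} if it takes countably many values and has finite Shannon entropy. This covers every variable with finitely many values, and every integer-valued variable with finite variance.

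\begin{question}\label{Q:main}
Which measure classes contain the spectral measure of a nonconstant discrete factor of iid on $T_{d}$? In particular, can such a spectral measure vanish on an interval inside the support of $\nu$?
\end{question}

For $\ZZ$ in place of $T_{d}$ the answer is classical. By Szeg\H{o}'s theorem, a stationary process whose spectral density is not log-integrable is determined by its past. If it is discrete it then has zero entropy, so it is not a nontrivial factor of a Bernoulli shift. Borichev--Sodin--Weiss \cite{BSW}, building on work of Szeg\H{o} and Helson, showed that a finitely valued process on $\ZZ$ with a gap in its spectrum is even periodic. They asked for further restrictions on such spectra, and for extensions to $\ZZ^{d}$. Question \ref{Q:main} is a nonamenable counterpart of their problem, although we do not know of a source which states it in this form. It includes the question of whether a factor of iid point process on $T_{d}$ can be \emph{stealthy} in the sense of Byl\'ehn \cite{Byl}, a condition which requires the spectral measure to vanish near $\pm2\sqrt{d-1}$. The stealthy processes found in \cite{Byl} are random lattice orbits.

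The argument of \cite{BSW} does not carry over to the tree. It uses monic polynomials which are small on the spectrum, and these do not exist for sets of logarithmic capacity greater than one. The support of $\nu$ has capacity $\sqrt{d-1}$. In fact, there are invariant $\{\pm1\}$-valued processes on $T_{3}$ whose spectral measure is absolutely continuous and has gaps (see Example \ref{E:gap}). For factors of iid, however, we have the following.

\begin{theorem}\label{T:tree}
Let $d\geq 3$, and let $X$ be a factor of iid on $T_{d}$ such that $X_{o}$ is nonconstant, discrete and has finite variance. Then $\mu_{X}=w\,d\nu$, where
\[\int\log w\,d\nu>-\infty.\]
In particular $\mu_{X}$ is equivalent to $\nu$.
\end{theorem}

Thus exactly one measure class occurs in Question \ref{Q:main}. The theorem also limits the depth of a zero: $w(t)$ cannot be $O(e^{-c/|t-t_{0}|})$ at an interior point $t_{0}$ of the support of $\nu$, nor $O(e^{-c/|t-t_{0}|^{3/2}})$ at an endpoint. The closest earlier result we know which links the spectrum of a process on $T_{d}$ to its marginal is that of Backhausz--Szegedy \cite{BS}. It concerns eigenvector processes arising from random regular graphs, whose spectral measure is a single atom.

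The same question makes sense for a countably infinite group $\Gamma$. Let $\Omega$ be a Bernoulli shift over $\Gamma$ and let $f=(f^{1},\dots,f^{n})\colon\Omega\to\RR^{n}$ be square-integrable. We write $\cH_{f}$ for the closed span in $L^{2}(\Omega)$ of the translates of the functions $f^{j}-\EE f^{j}$. The covariances of these translates form a positive operator $C_{f}$ affiliated with $M_{n}(L(\Gamma))$, where $L(\Gamma)$ is the group von Neumann algebra. Two basic invariants are the von Neumann dimension of $\cH_{f}$ and the Fuglede--Kadison determinant $\det C_{f}$. We write $\det^{+}C_{f}$ for the determinant of $C_{f}$ on the orthogonal complement of its kernel. It may help to keep in mind the case $\Gamma=\ZZ$, $n=1$, where these two invariants are the Lebesgue measure of the set on which the spectral density is positive, and the geometric mean of the density.

The Koopman representation on mean zero functions is a multiple of the left regular representation, and results of Hayes \cite{Hay} and Seward \cite{Sew} show that this reflects positivity of entropy. It says nothing about which subrepresentation a given function generates. For example, Gaussian functions $f\colon\Omega\to\RR$ give every dimension in $[0,1]$. We show that discrete functions behave differently when $\Gamma$ is \emph{order-sofic} (Definition \ref{D:order}). This class contains all left-orderable amenable groups and all residually torsion-free nilpotent groups.

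\begin{theorem}\label{T:group}
Let $\Gamma$ be order-sofic, let $\Omega$ be a Bernoulli shift over $\Gamma$, and let $f\colon\Omega\to\RR^{n}$ be square-integrable.

(i): If $f$ takes values in $\ZZ^{n}$, then $\cH_{f}\cong\ell^{2}(\Gamma)^{\oplus r}$ for an integer $r$, and $\det^{+}C_{f}>0$.

(ii): If $n=1$ and $f$ is discrete and nonconstant, then $\cH_{f}\cong\ell^{2}(\Gamma)$ and $\det C_{f}>0$.
\end{theorem}

For instance, if $E$ is any measurable subset of a Bernoulli shift over a free group and $0<\PP(E)<1$, then the translates of $\chi_{E}-\PP(E)$ span exactly one copy of the regular representation. When $f$ is a finite integer linear combination of independent signs, the integrality in (i) is the strong Atiyah conjecture over $\mathbb Q$. That case is known for the groups just listed (see \cite{Lin}, \cite{JL}). The point of (i) is that $f$ may be nonlinear and may depend on infinitely many coordinates, so that $C_{f}$ need not lie in the group algebra. For $\Gamma=\ZZ$, (i) follows from Kolmogorov's zero-one law and the theory of regular multivariate processes \cite{WM}.

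Let us describe the proof of (i). We model $f$ on a sofic approximation and estimate the entropy per site of a sum of $k$ independent copies. Each new copy increases this entropy by at least $(\dim\cH_{f}-o(1))/2k$. The reason is that the sum can be used to estimate the Walsh functions of one summand, and these behave like independent signs under small exponential tilts. On the other hand, we can reveal the sites one at a time, in an order which imitates a left order on $\Gamma$. An integer which is linearly predictable from its past then costs a bounded amount of entropy, whatever the value of $k$. So the entropy is at most $\frac{r}{2}\log k+O(1)$, where $r$ is the number of coordinates which are not linearly predictable. Hence $\dim\cH_{f}\leq r$, and the reverse inequality comes from the Gram--Schmidt process. For Theorem \ref{T:tree} one more idea is needed, since no torsion-free group acts simply transitively on $T_{d}$ when $d$ is odd. We use a group with two orbits, and an order for which the adjacency operator carries unpredictability from one orbit to the other.

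Nontrivial factors of Bernoulli shifts have positive entropy with respect to every sofic approximation, by a theorem of Kerr \cite{Kerr}. Our last result says that at the level of positive entropy the determinant condition cannot be improved. A process $(X_{g})_{g\in\Gamma}$ is \emph{dominated by} a positive operator $C$ if there is a $K>0$ with $\Var(\sum_{g}a_{g}X_{g})\leq K\|C^{1/2}a\|_{2}^{2}$ for all finitely supported $a\colon\Gamma\to\RR$.

\begin{theorem}\label{T:converse}
Let $\Gamma$ be order-sofic and let $C$ be the covariance operator of a square-integrable function $\Omega\to\RR$ on a Bernoulli shift. The following are equivalent.

(a): $\det C>0$.

(b): For every sofic approximation of $\Gamma$, there is an invariant $\{-1,0,1\}$-valued process which is dominated by $C$ and has positive entropy with respect to that approximation.
\end{theorem}

We do not claim that the processes in (b) can be taken to be factors of iid.

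\section{Ordered Sofic Approximations}\label{S:order}

Throughout, $\Gamma$ is a countably infinite group, Hilbert spaces and matrices are real, and $[n]=\{1,\dots,n\}$. Given finite sets $V_{i}$, we say that a property holds \emph{for most $v$} if the proportion of $v\in V_{i}$ which satisfy it tends to $1$ as $i\to\infty$.

\begin{definition}
Let $\sigma_{i}\colon\Gamma\to\Sym(V_{i})$ be maps, and write $v\cdot g=\sigma_{i}(g)^{-1}(v)$. They form a \emph{sofic approximation} if for all $g,h\in\Gamma$ we have $(v\cdot g)\cdot h=v\cdot(gh)$ for most $v$, and for all $g\neq h$ we have $v\cdot g\neq v\cdot h$ for most $v$.
\end{definition}

It follows that $v\cdot e=v$ for most $v$, and that $|V_{i}|\to\infty$. We let $\Gamma$ act on $I=\Gamma\times[n]$ by $g(h,j)=(gh,j)$, and we put $o_{j}=(e,j)$. For $\alpha=(g,l)\in I$ and $v\in V_{i}$ we write $v\cdot\alpha=(v\cdot g,l)\in V_{i}\times[n]$. The next definition is a deterministic version of the ordered sofic approximations considered by Brice\~no in \cite{Bri}.

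\begin{definition}\label{D:order}
A $\Gamma$-invariant total order on $I$ is \emph{approximable} if there are a sofic approximation and total orders on the sets $V_{i}\times[n]$ such that, whenever $\alpha<o_{j}$, we have $v\cdot\alpha<(v,j)$ for most $v$. We say that $\Gamma$ is \emph{order-sofic} if it has an approximable order with $n=1$.
\end{definition}

If $\Gamma$ is order-sofic, then the lexicographic order on $\Gamma\times[n]$, comparing group elements first, is approximable. The restriction of an approximable order to $\Gamma\times N$, for $\varnothing\neq N\subseteq[n]$, is approximable. A group admitting an invariant order on $I$ is left-orderable, and so torsion-free.

\begin{lemma}\label{L:examples}
Let $F_{1}\subseteq F_{2}\subseteq\cdots$ be finite sets with union $\Gamma$. Let $\Lambda_{m}$ be amenable groups, and let $\pi_{m}\colon F_{m}\to\Lambda_{m}$ be injective maps with $\pi_{m}(gh)=\pi_{m}(g)\pi_{m}(h)$ whenever $g,h,gh\in F_{m}$. Let $<_{m}$ be an invariant total order on $\Lambda_{m}\times[n]$. Then the pullbacks of the orders $<_{m}$ converge pointwise along a subsequence, and every such limit is an approximable order on $I$.
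\end{lemma}

\begin{proof}
A diagonal argument gives the subsequence. The limit is total since the $\pi_{m}$ are injective, and invariant since they are multiplicative. Choose nonempty finite sets $V_{m}\subseteq\Lambda_{m}$ with $|V_{m}\pi_{m}(g)\setminus V_{m}|\leq|V_{m}|/m$ for $g\in F_{m}$. For $g\in F_{m}$, let $v\mapsto v\cdot g$ be a permutation of $V_{m}$ which agrees with $v\mapsto v\pi_{m}(g)$ whenever the latter lies in $V_{m}$. For other $g$ choose any permutation. This is a sofic approximation. Order $V_{m}\times[n]$ by $<_{m}$. If $(g,l)<o_{j}$, then $(\pi_{m}(g),l)<_{m}(e,j)$ for large $m$. By invariance, $(v\pi_{m}(g),l)<_{m}(v,j)$ for all $v$.
\end{proof}

So left-orderable amenable groups are order-sofic. So are residually torsion-free nilpotent groups, since torsion-free nilpotent groups are bi-orderable and are closed under finite products. This covers free groups, orientable surface groups \cite{Bau}, right-angled Artin groups \cite{DK}, and their subgroups.

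We now fix notation for covariances, referring to \cite{Luck} for dimensions and determinants. Let $\cM\cong M_{n}(L(\Gamma))$ be the algebra of bounded operators on $\ell^{2}(I)$ which commute with $\Gamma$. Its trace is $\Tr T=\sum_{j}T(o_{j},o_{j})$. An element of $L^{1}(\cM)$ is determined by its matrix entries, and $L^{2}(\cM)$ consists of the $\Gamma$-invariant matrices with square-summable columns. For positive $T\in L^{1}(\cM)$ we have $\det T=\exp\Tr\log T$, which is taken to be $0$ if $T$ has a kernel. We use the standard facts that for $t>0$ the map $T\mapsto\Tr\log(t+T)$ is monotone and $\|\cdot\|_{1}$-continuous on positive operators, and that it decreases to $\log\det T$ as $t\to0$.

If $\cH$ is a closed invariant subspace of $\ell^{2}(\Gamma\times\NN)$, then
\[\dim\cH=\sum_{j\in\NN}\|P_{\cH}\delta_{(e,j)}\|^{2}.\]
This depends only on the representation $\cH$. It is additive, it vanishes only for $\cH=0$, and $\dim\ell^{2}(\Gamma)=1$.

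A \emph{stationary family} is a family $(x_{\alpha})_{\alpha\in I}$ in a multiple of the regular representation with $x_{g\alpha}=gx_{\alpha}$. The map $\delta_{\alpha}\mapsto x_{\alpha}$ closes to an equivariant operator $T$. Its \emph{covariance} $C=T^{*}T$ is the positive element of $L^{1}(\cM)$ with entries $\ip{x_{\alpha},x_{\beta}}$. By the polar decomposition, the closed span of the family is isomorphic to $(\ker C)^{\perp}$.

Given an invariant order on $I$, let $\zeta_{\alpha}$ be the component of $x_{\alpha}$ orthogonal to $\{x_{\beta}:\beta<\alpha\}$. We call $\zeta_{\alpha}$ the \emph{innovation} at $\alpha$, and we call $s_{j}=\|\zeta_{o_{j}}\|$ the \emph{prediction errors}. The innovations are pairwise orthogonal, and $\zeta_{g\alpha}=g\zeta_{\alpha}$.

The following is one half of Szeg\H{o}'s formula. For lexicographic orders it is contained in work of Helson--Lowdenslager \cite{HL}, Arveson \cite{Arv} and Labuschagne \cite{Lab}; see also Theorem B of Austin \cite{Aus}. We need it for other orders, so we give a proof.

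\begin{lemma}\label{L:jensen}
For an approximable order on $I$ and any stationary family, $\det C\geq s_{1}^{2}\cdots s_{n}^{2}$.
\end{lemma}

\begin{proof}
We may assume that all $s_{j}>0$. Set $\Phi(\alpha,\beta)=\ip{x_{\beta},\zeta_{\alpha}}/\|\zeta_{\alpha}\|$. By Bessel's inequality, $\Phi\in L^{2}(\cM)$ and $\Phi^{*}\Phi\leq C$. Moreover $\Phi(\alpha,\beta)=0$ for $\alpha>\beta$, and $\Phi(o_{j},o_{j})=s_{j}$.

Let $\Psi$ be obtained from $\Phi$ by keeping the diagonal and finitely many other $\Gamma$-orbits of entries. Let $W_{j}$ be the finite set of $\alpha\neq o_{j}$ with $\Psi(\alpha,o_{j})\neq0$. Call $v\in V_{i}$ good if, for every $j$, the points $v\cdot\alpha$ with $\alpha\in W_{j}$ are distinct and precede $(v,j)$. Most $v$ are good. Define a matrix $\Psi_{i}$ on $V_{i}\times[n]$ as follows. Column $(v,j)$ has diagonal entry $s_{j}$. If $v$ is good, it also has the entry $\Psi(\alpha,o_{j})$ in row $v\cdot\alpha$ for each $\alpha\in W_{j}$. All other entries are zero.

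The matrix $\Psi_{i}$ is triangular, so $\det\Psi_{i}=(s_{1}\cdots s_{n})^{|V_{i}|}$. The norms $\|\Psi_{i}\|$ are bounded. By soficity, $|V_{i}|^{-1}\operatorname{tr}((\Psi_{i}^{*}\Psi_{i})^{p})\to\Tr((\Psi^{*}\Psi)^{p})$ for every $p\geq0$. Hence for $t>0$,
\[\Tr\log(t+\Psi^{*}\Psi)=\lim_{i\to\infty}\frac{1}{|V_{i}|}\log\det(t+\Psi_{i}^{*}\Psi_{i})\geq\sum_{j}\log s_{j}^{2}.\]
Let $\Psi\to\Phi$ in $L^{2}$, so that $\Psi^{*}\Psi\to\Phi^{*}\Phi$ in $L^{1}$. We find that $\Tr\log(t+C)\geq\sum_{j}\log s_{j}^{2}$, and we let $t\to0$.
\end{proof}

\section{Entropy Estimates for Factors of Bernoulli Shifts}\label{S:entropy}

In this section $\Gamma$ is torsion-free and comes with a fixed sofic approximation. Every Bernoulli shift with a standard base is a factor of
\[\Omega=\{\pm1\}^{\Gamma\times\NN}\]
with the uniform measure, so we work with this one. For a function $u$ on $\Omega$ and $g\in\Gamma$, we write $u_{g}$ for $u$ evaluated at $(\omega(gh,t))_{h,t}$. If $u$ is $\RR^{n}$-valued and $\alpha=(g,j)$, we write $u_{\alpha}$ for the $j$-th coordinate of $u_{g}$. A function is \emph{local} if it depends on finitely many coordinates.

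Let $\omega$ be uniform in $\{\pm1\}^{V_{i}\times\NN}$. For $v\in V_{i}$ define $\omega^{v}\in\Omega$ by $\omega^{v}(h,t)=\omega(v\cdot h,t)$. The \emph{model} of a local function $u$ is the random function $u^{(i)}(v)=u(\omega^{v})$ on $V_{i}$. If $u$ is $\RR^{n}$-valued, we regard $u^{(i)}$ as a function on $V_{i}\times[n]$. Soficity gives the following.

\begin{quote}
(L) Given finitely many local functions $u$ and finitely many $g\in\Gamma$, for most $v$ the variables $u^{(i)}(v\cdot g)$ have the same joint law as the variables $u_{g}$.
\end{quote}

All of this applies equally to $\Omega^{k}$, using $k$ independent labelings $\omega_{1},\dots,\omega_{k}$. We write $H$ for Shannon entropy and $\mathrm I$ for mutual information. Our upper bounds come from the next two lemmas.

\begin{lemma}\label{L:chain}
Suppose that the sofic approximation witnesses approximability of an order on $I$. Let $u\colon\Omega^{k}\to\RR^{n}$ be local, and let $W_{j}\subseteq\{\alpha:\alpha<o_{j}\}$ be finite. Then
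\[\limsup_{i\to\infty}\frac{H(u^{(i)})}{|V_{i}|}\leq\sum_{j=1}^{n}H\big(u_{o_{j}}\,\big|\,(u_{\alpha})_{\alpha\in W_{j}}\big).\]
\end{lemma}

\begin{proof}
Apply the chain rule along the order on $V_{i}\times[n]$. For most $v$, all the points $v\cdot\alpha$ with $\alpha\in W_{j}$ precede $(v,j)$, and (L) applies. For these $v$, the term indexed by $(v,j)$ is at most the $j$-th summand on the right. The remaining terms are bounded, since $u$ takes finitely many values.
\end{proof}

\begin{lemma}\label{L:gauss}
If $N$ is integer-valued, $Z$ is discrete and $M$ is a real function of $Z$, then
\[H(N\mid Z)\leq\tfrac12\log\big(2\pi e\,(\EE(N-M)^{2}+\tfrac1{12})\big).\]
\end{lemma}

\begin{proof}
Let $U$ be independent of $(N,Z)$ and uniform on $[-\frac12,\frac12]$. Conditionally on $Z$, the entropy of $N$ is the differential entropy of $N-M+U$. Gaussians maximize differential entropy for a given second moment (see \cite{CT}). Now average over $Z$ and use concavity of the logarithm.
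\end{proof}

For the lower bounds we use the Walsh functions $\chi_{S}=\prod_{(h,t)\in S}\omega(h,t)$, where $S\subseteq\Gamma\times\NN$ is finite and nonempty. They form an orthonormal basis of the mean zero functions on $\Omega$. Since $\Gamma$ is torsion-free, it permutes them freely. Choose representatives $y_{j}=\chi_{S_{j}}$, $j\in\NN$, for the orbits. This identifies the mean zero functions with $\ell^{2}(\Gamma\times\NN)$, and so
\begin{equation}\label{E:dim}
\dim\cH_{f}=\sum_{j}\|P_{\cH_{f}}y_{j}\|_{2}^{2}.
\end{equation}

\begin{lemma}\label{L:mgf}
For all $\Delta\geq1$ and $\varepsilon>0$ there is an $\eta>0$ with the following property. Let $(\chi_{a})$ be finitely many distinct nonconstant Walsh functions of independent uniform signs, each sharing a coordinate with at most $\Delta$ others. If $|\theta_{a}|\leq\eta$ for all $a$, then
\[\log\EE\exp\Big(\sum_{a}\theta_{a}\chi_{a}\Big)\leq\Big(\frac12+\varepsilon\Big)\sum_{a}\theta_{a}^{2}.\]
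\end{lemma}

\begin{proof}
Since $e^{\theta\chi}=(1+\chi\tanh\theta)\cosh\theta$, the expectation equals
\[\prod_{a}\cosh\theta_{a}\cdot\sum_{B}\prod_{a\in B}\tanh\theta_{a},\]
where $B$ runs over the sets of indices with $\prod_{a\in B}\chi_{a}=1$. Join two indices if the corresponding functions share a coordinate. Each connected component of such a $B$ again has product $1$. It therefore has at least three elements, as the $\chi_{a}$ are distinct and nonconstant. So the sum over $B$ is at most
\[\exp\Big(\sum_{\substack{B\text{ connected}\\ |B|\geq3}}\ \prod_{a\in B}|\theta_{a}|\Big).\]
If $|B|=m$, then $\prod_{a\in B}|\theta_{a}|\leq\eta^{m-2}\sum_{a\in B}\theta_{a}^{2}$. A given index lies in at most $\Delta^{2m}$ connected sets of size $m$, since each is the range of a walk of length $2(m-1)$ starting at that index. Thus the exponent is at most $\sum_{a}\theta_{a}^{2}\sum_{m\geq3}\Delta^{2m}\eta^{m-2}$. This is at most $\varepsilon\sum_{a}\theta_{a}^{2}$ for small $\eta$. Finally, $\log\cosh\theta\leq\theta^{2}/2$.
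\end{proof}

\begin{lemma}\label{L:info}
Let $J\in\NN$ and $\varepsilon>0$. There are an $\eta>0$ and sets $V_{i}'\subseteq V_{i}$, containing most $v$, with the following property. Let $Z$ be a random variable with finitely many values, jointly distributed with a uniform $\omega\in\{\pm1\}^{V_{i}\times\NN}$. Let $\theta_{v,j}$ be functions of $Z$ with $|\theta_{v,j}|\leq\eta$. Then
\[\mathrm I(\omega;Z)\geq\sum_{v\in V_{i}'}\sum_{j\leq J}\Big(\EE\big[\theta_{v,j}\,y_{j}^{(i)}(v)\big]-\Big(\frac12+\varepsilon\Big)\EE\theta_{v,j}^{2}\Big).\]
\end{lemma}

\begin{proof}
Choose a finite symmetric $F\subseteq\Gamma$ containing $e$ with $S_{j}\subseteq F\times\NN$ for $j\leq J$. Let $V_{i}'$ be the set of $v$ such that $g\mapsto v\cdot g$ is injective on $F^{3}$, and $(v\cdot g)\cdot h=v\cdot(gh)$ for all $g,h\in F^{2}$. Such a $v$ satisfies $v\cdot e=v$. For $v\in V_{i}'$, the variable $y_{j}^{(i)}(v)$ is the Walsh function of the nonempty set $v\cdot S_{j}=\{(v\cdot h,t):(h,t)\in S_{j}\}$.

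Suppose that $v,v'\in V_{i}'$ and that $v\cdot S_{j}$ meets $v'\cdot S_{j'}$. Then $v\cdot h=v'\cdot h'$ for some $h,h'\in F$, so $v'=v\cdot g$ with $g=hh'^{-1}\in F^{2}$. Hence each of these sets meets at most $\Delta=J|F|^{2}$ others. If the two sets are equal, then $v\cdot S_{j}=v\cdot(gS_{j'})$, and injectivity gives $S_{j}=gS_{j'}$. This forces $j=j'$, $g=e$ and $v=v'$.

So Lemma \ref{L:mgf} applies to the vector $Y=(y_{j}^{(i)}(v))_{v\in V_{i}',j\leq J}$. Let $\eta$ be as in that lemma. By the Gibbs variational inequality, the relative entropy of the law of $Y$ given $Z=z$, with respect to the law of $Y$, is at least
\[\EE[\ip{\theta(z),Y}\mid Z=z]-\log\EE e^{\ip{\theta(z),Y}}\geq\EE[\ip{\theta(z),Y}\mid Z=z]-\Big(\frac12+\varepsilon\Big)\|\theta(z)\|^{2}.\]
Averaging over $z$ gives the stated lower bound for $\mathrm I(Y;Z)$, and $\mathrm I(\omega;Z)\geq\mathrm I(Y;Z)$.
\end{proof}

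Our first application is a variant of Kerr's theorem \cite{Kerr} that Bernoulli shifts have completely positive entropy. From now on, the prediction errors of $f$ are those of the stationary family $(f_{\alpha}-\EE f_{\alpha})_{\alpha\in I}$.

\begin{proposition}\label{P:nondet}
Fix an approximable order on $I$. If $f\colon\Omega\to\RR^{n}$ is square-integrable, discrete and nonconstant, then $s_{j}>0$ for some $j$.
\end{proposition}

\begin{proof}
Use a sofic approximation which witnesses approximability. Choose local functions $u_{m}\colon\Omega\to\RR^{n}$ such that, for each coordinate $j$,
\begin{equation}\label{E:rokhlin}
\PP(u_{m}^{j}\neq f^{j})+H(u_{m}^{j}\mid f^{j})+H(f^{j}\mid u_{m}^{j})\to0.
\end{equation}
To find these, first replace all but finitely many values of $f^{j}$ by a single value, using $H(f^{j})<\infty$. Then approximate in probability by a local function with the same finite range, and use Fano's inequality.

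Choose $l$ and $a$ with $0<\PP(f^{l}=a)<1$. Some Walsh function has a nonzero inner product $c$ with the indicator of $\{f^{l}=a\}$, and we may take it to be $y_{1}$. Apply Lemma \ref{L:info} with $J=1$, $\varepsilon=\frac12$ and $Z=u_{m}^{(i)}$. Let $\theta_{v,1}$ equal $t$ if $u_{m}^{(i)}(v,l)=a$, and $0$ otherwise, where $|t|\leq\eta$. By (L),
\[\liminf_{m\to\infty}\liminf_{i\to\infty}\frac{H(u_{m}^{(i)})}{|V_{i}|}\geq tc-t^{2}.\]
Fix $t$ so that $tc-t^{2}>0$.

Suppose that all $s_{j}$ vanish. Then $f_{o_{j}}$ is measurable with respect to $(f_{\alpha})_{\alpha<o_{j}}$. Since $f$ has finite entropy, there are finite sets $W_{j}\subseteq\{\alpha:\alpha<o_{j}\}$ with
\[\sum_{j}H\big(f_{o_{j}}\,\big|\,(f_{\alpha})_{\alpha\in W_{j}}\big)<tc-t^{2}.\]
By (\ref{E:rokhlin}), the corresponding sums for $u_{m}$ converge to the left side. This contradicts Lemma \ref{L:chain}.
\end{proof}

We now turn to sums of independent copies. Let $f\colon\Omega\to\ZZ^{n}$ be square-integrable, and fix local functions $u_{m}\colon\Omega\to\ZZ^{n}$ converging to $f$ in $L^{2}$. Define local functions on $\Omega^{k}$ by
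\[U_{m,k}=u_{m}(\omega_{1})+\dots+u_{m}(\omega_{k}).\]
Fix a free ultrafilter $\mathcal U$ on $\NN$, and set
\[h_{k}=\lim_{m\to\mathcal U}\lim_{i\to\mathcal U}\frac{H(U_{m,k}^{(i)})}{|V_{i}|}.\]
This is finite by subadditivity, (L) and Lemma \ref{L:gauss}. The next proposition is the main step, and it does not involve an order. The identity for entropy increments used in its proof is familiar from the theory of random walks \cite{KV}.

\begin{proposition}\label{P:growth}
We have $\displaystyle\liminf_{k\to\infty}k(h_{k}-h_{k-1})\geq\tfrac12\dim\cH_{f}$. Consequently
\[\liminf_{k\to\infty}\frac{h_{k}}{\log k}\geq\tfrac12\dim\cH_{f}.\]
\end{proposition}

\begin{proof}
Let $D=\dim\cH_{f}\leq n$ and let $0<\varepsilon<\frac12$. By (\ref{E:dim}), we can find $J\in\NN$ and finite linear combinations $z_{1},\dots,z_{J}$ of the functions $f_{\alpha}-\EE f_{\alpha}$ with
\begin{equation}\label{E:test}
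\sum_{j\leq J}\Big(\ip{z_{j},y_{j}}-\Big(\frac12+\varepsilon\Big)\|z_{j}\|_{2}^{2}\Big)\geq\Big(\frac12-\varepsilon\Big)D-\varepsilon.
\end{equation}
Indeed, take $J$ large and $z_{j}$ close to $P_{\cH_{f}}y_{j}$. Let $\eta$ be given by Lemma \ref{L:info}. Note that $\eta$ does not depend on $k$.

On $\Omega^{k}$, put
\[Z_{j}=z_{j}(\omega_{1})+\dots+z_{j}(\omega_{k}),\qquad\theta_{j}=\max(-\eta,\min(\eta,Z_{j}/k)).\]
Let $S=f(\omega_{1})+\dots+f(\omega_{k})$. Then $Z_{j}$ is an affine function of $(S_{\alpha})_{\alpha\in W}$ for a finite set $W\subseteq I$. Hence $\theta_{j}=\Theta_{j}((S_{\alpha})_{\alpha\in W})$, where $\Theta_{j}$ is Lipschitz and $|\Theta_{j}|\leq\eta$.

In the model, $U_{m,k}^{(i)}$ is the sum of $U_{m,k-1}^{(i)}$ and a function of the independent labeling $\omega_{k}$. Therefore
\[H(U_{m,k}^{(i)})-H(U_{m,k-1}^{(i)})=H(U_{m,k}^{(i)})-H(U_{m,k}^{(i)}\mid\omega_{k})=\mathrm I(\omega_{k};U_{m,k}^{(i)}).\]
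Apply Lemma \ref{L:info} to $\omega_{k}$, with $Z=U_{m,k}^{(i)}$ and $\theta_{v,j}=\Theta_{j}((Z(v\cdot\alpha))_{\alpha\in W})$. Divide by $|V_{i}|$. Let $i\to\mathcal U$ using (L), and then let $m\to\mathcal U$ using that $\Theta_{j}$ is bounded and Lipschitz. We obtain
\begin{equation}\label{E:increment}
h_{k}-h_{k-1}\geq\sum_{j\leq J}\Big(\EE[\theta_{j}\,y_{j}(\omega_{k})]-\Big(\frac12+\varepsilon\Big)\EE\theta_{j}^{2}\Big).
\end{equation}

Since $z_{j}$ has mean zero,
\[\EE\theta_{j}^{2}\leq\frac{\|z_{j}\|_{2}^{2}}{k},\qquad\EE\Big[\frac{Z_{j}}{k}\,y_{j}(\omega_{k})\Big]=\frac{\ip{z_{j},y_{j}}}{k}.\]
It remains to control the truncation. The function $Z_{j}/k-\theta_{j}$ is symmetric in $\omega_{1},\dots,\omega_{k}$. So in computing its inner product with $y_{j}(\omega_{k})$, we may replace $y_{j}(\omega_{k})$ by $k^{-1}\sum_{l}y_{j}(\omega_{l})$, which has norm $k^{-1/2}$. Thus
\[\Big|\EE\Big[\Big(\frac{Z_{j}}{k}-\theta_{j}\Big)y_{j}(\omega_{k})\Big]\Big|\leq\frac1k\Big(\EE\Big[\frac{Z_{j}^{2}}{k}\,;\ \frac{Z_{j}^{2}}{k}>\eta^{2}k\Big]\Big)^{1/2}.\]
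The variables $Z_{j}/\sqrt k$ converge in law by the central limit theorem, and their second moments equal that of the limit. So the variables $Z_{j}^{2}/k$ are uniformly integrable, and the right side is $o(1/k)$.

By (\ref{E:test}) and (\ref{E:increment}), we conclude that $\liminf_{k}k(h_{k}-h_{k-1})\geq(\frac12-\varepsilon)D-\varepsilon$. Let $\varepsilon\to0$. The last assertion follows by summing over $k$.
\end{proof}

\section{An Atiyah-Type Theorem for Integer-Valued Factors}\label{S:atiyah}

Comparing the two kinds of entropy estimate shows that an integer-valued factor is a one-sided moving average of its innovations.

\begin{theorem}\label{T:wold}
Fix an approximable order on $I$, and let $f\colon\Omega\to\ZZ^{n}$ be square-integrable. Let $r$ be the number of nonzero prediction errors of $f$. Then the nonzero innovations form an orthogonal basis of $\cH_{f}$. In particular $\cH_{f}\cong\ell^{2}(\Gamma)^{\oplus r}$. Moreover,
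\[{\det}^{+}C_{f}\geq\prod_{j:\,s_{j}>0}s_{j}^{2}.\]
\end{theorem}

\begin{proof}
Define $h_{k}$ using a sofic approximation which witnesses approximability. Let $\delta>0$. For each $j$, choose a finite set $W_{j}\subseteq\{\alpha:\alpha<o_{j}\}$ and real coefficients $c_{j,\alpha}$ with
\[\Var\Big(f_{o_{j}}-\sum_{\alpha\in W_{j}}c_{j,\alpha}f_{\alpha}\Big)<s_{j}^{2}+\delta.\]
The same inequality holds with $u_{m}$ in place of $f$ when $m$ is large. Passing to $U_{m,k}$ multiplies the variance by $k$. Apply Lemma \ref{L:chain}, and then Lemma \ref{L:gauss} with $M$ equal to this linear predictor plus the appropriate constant. Letting $\delta\to0$, we get
\[h_{k}\leq\sum_{j=1}^{n}\tfrac12\log\big(2\pi e\,(ks_{j}^{2}+\tfrac1{12})\big)=\frac r2\log k+O(1).\]
So $\dim\cH_{f}\leq r$ by Proposition \ref{P:growth}.

The nonzero innovations are orthogonal and form $r$ free $\Gamma$-orbits. They therefore span a subspace of $\cH_{f}$ isomorphic to $\ell^{2}(\Gamma)^{\oplus r}$. Its orthogonal complement in $\cH_{f}$ has dimension zero, and so is zero.

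For the last assertion we may assume $r>0$. Write $C=C_{f}$ and $N=\{j:s_{j}>0\}$, and let $p$ be the projection onto $\ell^{2}(\Gamma\times N)$. The subfamily indexed by $\Gamma\times N$ has covariance $pCp$. Its prediction errors are at least the $s_{j}$, $j\in N$, since we are projecting onto smaller subspaces. By Lemma \ref{L:jensen}, the operator $pCp$ is injective on $\ell^{2}(\Gamma\times N)$ and has determinant at least $\prod_{j\in N}s_{j}^{2}$ there.

The operator $C^{1/2}pC^{1/2}$ has the same spectral distribution as $pCp$ away from zero, so its support has dimension $r$. Since $C^{1/2}pC^{1/2}\leq C$ and the support of $C$ also has dimension $r$, the two supports agree. Monotonicity of the determinant on this common support finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:group}]
Part (i) is Theorem \ref{T:wold} for the lexicographic order. In part (ii), Proposition \ref{P:nondet} gives $s_{1}>0$, and so $\det C_{f}>0$ by Lemma \ref{L:jensen}. In particular $C_{f}$ is injective, which gives $\cH_{f}\cong\ell^{2}(\Gamma)$.
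\end{proof}

\begin{cor}
Suppose that $\Gamma$ has an order-sofic subgroup $\Gamma_{0}$ of finite index $m$. If $f$ is a square-integrable $\ZZ^{n}$-valued function on a Bernoulli shift over $\Gamma$, then $\dim\cH_{f}\in\frac1m\ZZ$.
\end{cor}

\begin{proof}
The action of $\Gamma_{0}$ is again a Bernoulli shift. Write $\Gamma=\bigsqcup_{t}\Gamma_{0}t$, and apply Theorem \ref{T:group} to $\Gamma_{0}$ and the $\ZZ^{mn}$-valued function $(f_{t})_{t}$. Restriction to $\Gamma_{0}$ multiplies dimensions by $m$.
\end{proof}

This applies to infinite finitely generated Coxeter groups and to fundamental groups of closed hyperbolic $3$-manifolds, as these virtually embed in right-angled Artin groups (see \cite{HW1}, \cite{HW2}, \cite{Agol}). Denominators do occur when there is torsion. If $g$ has order $p$ and $f=\sum_{l=0}^{p-1}\omega(g^{l},1)$, then $\dim\cH_{f}=1/p$.

\section{Szeg\H{o}'s Theorem for Regular Trees}\label{S:tree}

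We identify $T_{d}$ with the Cayley graph of
\[G=\ip{t_{1},\dots,t_{d}\mid t_{1}^{2}=\dots=t_{d}^{2}=e},\]
with edges $\{x,xt_{c}\}$ and root $o=e$. Let $\Gamma$ be the subgroup of words of even length, which is free of rank $d-1$. We identify the vertex set with $I=\Gamma\times\{1,2\}$ by $(g,1)=g$ and $(g,2)=gt_{1}$, and we call the second coordinate the \emph{type} of a vertex.

\begin{lemma}\label{L:treeorder}
There are an approximable order on $I$ and a map $x\mapsto x^{-}$, sending each vertex to one of its neighbors, with the following property. If $y$ is adjacent to $x$, $y\geq z$ and $x\leq z^{-}$, then $y=z$ and $x=z^{-}$.
\end{lemma}

\begin{proof}
Put $a_{1}=3$, $a_{2}=-3$, and $a_{c}=1$ for $c\geq3$. Define a height function on $T_{d}$ by $\hgt(e)=0$ and
\[\hgt(gt_{c})-\hgt(g)=a_{c},\qquad g\in\Gamma,\ c\in[d].\]
Then $\hgt(gx)=\hgt(g)+\hgt(x)$ for $g\in\Gamma$. The parity of the height of a vertex determines its type. The heights of adjacent vertices differ by at most $3$, and each vertex $x$ has exactly one neighbor $x^{-}$ of height $\hgt(x)-3$. Explicitly,
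\begin{equation}\label{E:down}
(g,1)^{-}=(gt_{2}t_{1},2),\qquad(g,2)^{-}=(g,1).
\end{equation}

Let $\Lambda_{m}$ be the free nilpotent quotient of $\Gamma$ of class $m$, and fix a bi-invariant order on it. The homomorphism $\hgt|_{\Gamma}$ factors through $\Lambda_{m}$, so heights make sense on $\Lambda_{m}\times\{1,2\}$. Order this set by comparing heights first. Points of equal height have equal type, and we compare them using the order on $\Lambda_{m}$. This is an invariant total order.

Every finite subset of $\Gamma$ injects into $\Lambda_{m}$ for large $m$. Pass to a subsequence along which the orders on $\Lambda_{m}$ converge to an order on $\Gamma$, necessarily bi-invariant. By Lemma \ref{L:examples}, we get an approximable order on $I$ which compares heights first, and breaks ties using this bi-invariant order. By (\ref{E:down}) and right invariance, the map $x\mapsto x^{-}$ is strictly increasing.

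Now suppose that $y$ is adjacent to $x$, $y\geq z$ and $x\leq z^{-}$. Then $\hgt(y)\geq\hgt(z)\geq\hgt(x)+3$, and hence $x=y^{-}$. So $z^{-}\leq y^{-}=x\leq z^{-}$. This gives $x=z^{-}$ and $y=z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:tree}]
By the theorem of Backhausz--Vir\'ag \cite{BV} quoted in the introduction, $\mu_{X}=w\,d\nu$ for some nonnegative $w\in L^{1}(\nu)$. Define vectors in $\ell^{2}(T_{d})$ by
\[b_{x}=w^{1/2}(A)\delta_{x}.\]
Both $\ip{b_{x},b_{y}}$ and $\Cov(X_{x},X_{y})$ depend only on the distance from $x$ to $y$. They have the same pairing with $A^{k}\delta_{o}$ when $x=o$, namely $\int t^{k}w\,d\nu$. The vectors $A^{k}\delta_{o}$ span the finitely supported radial functions, and so
\[\ip{b_{x},b_{y}}=\Cov(X_{x},X_{y})\qquad\text{for all }x,y.\]
Thus $(b_{x})_{x\in I}$ is a stationary family for $\Gamma$ with covariance $w(A)$. For the order of Lemma \ref{L:treeorder}, it has the same prediction errors $s_{1},s_{2}$ as $X$.

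The iid labels on $T_{d}$ form a Bernoulli shift over $\Gamma$, and $X$ is generated by the discrete function $f=(X_{e},X_{t_{1}})$. By Proposition \ref{P:nondet}, at least one of $s_{1},s_{2}$ is positive. So there is a vertex $z$ at which the innovation $\zeta$ of $(b_{x})$ is nonzero. We have $\ip{b_{y},\zeta}=0$ for $y<z$, and $\ip{b_{z},\zeta}\neq0$.

Since $A$ is self-adjoint and commutes with $w^{1/2}(A)$,
\[\ip{b_{x},A\zeta}=\sum_{y\text{ adjacent to }x}\ip{b_{y},\zeta}.\]
Only the terms with $y\geq z$ contribute. By Lemma \ref{L:treeorder}, the sum is zero for $x<z^{-}$, and equals $\ip{b_{z},\zeta}\neq0$ for $x=z^{-}$. Hence $b_{z^{-}}$ is not in the closed span of $\{b_{x}:x<z^{-}\}$. As $z$ and $z^{-}$ have different types, both $s_{1}$ and $s_{2}$ are positive. By Lemma \ref{L:jensen},
\[2\int\log w\,d\nu=\Tr\log w(A)\geq\log(s_{1}^{2}s_{2}^{2})>-\infty.\qedhere\]
\end{proof}

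\begin{cor}
Let $X$ be a factor of iid point process on $T_{d}$, where $X_{x}\in\{0,1,2,\dots\}$ is the number of points at $x$. If $X_{o}$ is nonconstant and has finite variance, then $X$ is not stealthy.
\end{cor}

\begin{proof}
By Lemma \ref{L:gauss}, $X_{o}$ is discrete. By Theorem \ref{T:tree}, $\mu_{X}$ charges every neighborhood of $\pm2\sqrt{d-1}$.
\end{proof}

The following example shows that the factor of iid hypothesis cannot be replaced by absolute continuity of the spectral measure. This is in contrast with the periodicity theorem of \cite{BSW}.

\begin{example}\label{E:gap}
Let $d=3$. Let $L$ be the semidirect product $(\ip{t_{1},t_{2}}\times\ip{\kappa})\rtimes\ip{t_{3}}$, where $\kappa$ is central of order two, $t_{3}t_{1}t_{3}=\kappa t_{1}$ and $t_{3}t_{2}t_{3}=\kappa t_{2}$. Let $p\colon G\to L$ be the natural homomorphism. Choose uniform signs $(\xi_{l})_{l\in L}$, independent except for the constraint $\xi_{\kappa l}=-\xi_{l}$, and put $X_{x}=\xi_{p(x)}$. This process is $G$-invariant. Applying an independent Haar-random automorphism fixing $o$ makes it $\Aut(T_{3})$-invariant, without changing $\Cov(X_{o},(A^{k}X)_{o})$.

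The spectral measure of $X$ is the distribution of $t_{1}+t_{2}+t_{3}$ under the canonical trace on $\RR(L)/(\kappa+1)$. In this algebra $t_{3}$ anticommutes with $t_{1}+t_{2}$, so
\[(t_{1}+t_{2}+t_{3})^{2}=1+(t_{1}+t_{2})^{2}.\]
The odd moments vanish, and $t_{1}+t_{2}$ is distributed as $2\cos\theta$ with $\theta$ uniform. So $\mu_{X}$ is the symmetric law of $\pm\sqrt{1+4\cos^{2}\theta}$. It is absolutely continuous with respect to $\nu$, and is supported on $[-\sqrt5,-1]\cup[1,\sqrt5]$.

Thus this measure is the spectral measure of an invariant $\{\pm1\}$-valued process, and by \cite{BV} it is also that of a Gaussian factor of iid. By Theorem \ref{T:tree}, it is not the spectral measure of any discrete factor of iid.
\end{example}

\section{A Converse for Processes of Positive Entropy}\label{S:converse}

We first recall Bowen's sofic entropy \cite{Bow}. Let $\mathsf A$ be a finite set. For $x\in\mathsf A^{V_{i}}$, put $x^{v}(h)=x(v\cdot h)$, and let $P_{x}$ be the average of the point masses at $x^{v}\in\mathsf A^{\Gamma}$ over $v\in V_{i}$. The entropy of an invariant measure $\mu$ on $\mathsf A^{\Gamma}$ is
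\[h_{(\sigma_{i})_{i}}(\mu)=\inf_{\mathcal O}\limsup_{i\to\infty}\frac1{|V_{i}|}\log|\{x\in\mathsf A^{V_{i}}:P_{x}\in\mathcal O\}|,\]
where $\mathcal O$ runs over the weak$^{*}$ neighborhoods of $\mu$. In this section $n=1$. We will need finite-dimensional approximations to an operator which do not lose any of its determinant.

\begin{lemma}\label{L:matrices}
Fix a sofic approximation, and let $B\in\cM$ satisfy $0\leq B\leq1$. There are symmetric positive definite matrices $B_{i}\leq1$ on $V_{i}$ such that, for all $g,h\in\Gamma$,
\[\frac1{|V_{i}|}\sum_{v}B_{i}(v\cdot g,v\cdot h)\to B(g,h),\qquad\liminf_{i\to\infty}\frac{\log\det B_{i}}{|V_{i}|}\geq\log\det B.\]
\end{lemma}

\begin{proof}
Let $0<\delta<1$ and put $\phi(t)=\min(1,\max(\delta,t))$. Choose a symmetric invariant matrix $Q$ on $\Gamma$, with finitely many nonzero entries in each row, such that $\|Q-B\|_{2}<\delta^{2}$. A Lipschitz function acts on self-adjoint operators with the same Lipschitz constant for $\|\cdot\|_{2}$. Applying this to $\phi$ and $\log\phi$ gives
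\[\|\phi(Q)-B\|_{2}<2\delta,\qquad\Tr\log\phi(Q)\geq\Tr\log\phi(B)-\delta\geq\log\det B-\delta.\]
Let $Q_{i}$ be the symmetric part of the operator $u\mapsto\big(\sum_{h}Q(e,h)u(v\cdot h)\big)_{v}$ on $\RR^{V_{i}}$. The norms $\|Q_{i}\|$ are bounded. For every polynomial $\psi$, soficity gives
\[\frac1{|V_{i}|}\sum_{v}\psi(Q_{i})(v\cdot g,v\cdot h)\to\psi(Q)(g,h).\]
By uniform approximation the same holds for $\psi=\phi$ and $\psi=\log\phi$. Take $B_{i}=\phi(Q_{i})$, and let $\delta$ tend to zero sufficiently slowly with $i$.
\end{proof}

The construction below takes the difference of two sign vectors which a noisy measurement cannot tell apart. It is a form of the pigeonhole argument used for partial colorings by Beck \cite{Beck}.

\begin{proof}[Proof of Theorem \ref{T:converse}]
(b) implies (a): Use a sofic approximation which witnesses approximability of a left order. Let $X$ be the process given by (b), with law $\mu$. Fix a finite set $W\subseteq\{g:g<e\}$ and a convex neighborhood $\mathcal O$ of $\mu$. Let $x$ be uniform on $\{x:P_{x}\in\mathcal O\}$, if this set is nonempty. As in Lemma \ref{L:chain},
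\[H(x)\leq\sum_{v}H\big(x(v\cdot e)\,\big|\,(x(v\cdot g))_{g\in W}\big)+o(|V_{i}|).\]
By concavity of conditional entropy, the sum is at most $|V_{i}|$ times the corresponding conditional entropy for the measure $\EE P_{x}\in\mathcal O$. Shrinking $\mathcal O$, we get
\[0<h_{(\sigma_{i})_{i}}(\mu)\leq H\big(X_{e}\,\big|\,(X_{g})_{g\in W}\big)\]
for every $W$. So $X_{e}$ is not measurable with respect to its past, and in particular its linear prediction error is positive. By domination, the stationary family $(C^{1/2}\delta_{g})_{g}$ also has positive prediction error. Lemma \ref{L:jensen} gives $\det C>0$.

(a) implies (b): Fix any sofic approximation, and let $B=C(C+t)^{-1}$ with $t>0$. Then $0\leq B\leq1$ and $B\leq C/t$. Since $\det C>0$, dominated convergence shows that $\log\det B\to0$ as $t\to0$. Fix $t$ so that
\[c=\log2+\tfrac12\log\det B>0,\]
and let $B_{i}$ be given by Lemma \ref{L:matrices}.

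Let $u$ be uniform in $\{\pm1\}^{V_{i}}$, let $\gamma$ be an independent standard Gaussian vector, and put
\[Y=(1-B_{i})^{1/2}u+B_{i}^{1/2}\gamma.\]
The covariance matrix of $Y$ is the identity. Comparing differential entropies gives $\mathrm I(u;Y)\leq-\frac12\log\det B_{i}$. Let $u'$ be a conditionally independent copy of $u$ given $Y$, and set
\[x=\tfrac12(u-u')\in\{-1,0,1\}^{V_{i}}.\]
Then
\begin{equation}\label{E:manymodels}
H(x)\geq H(u\mid u',Y)=H(u\mid Y)\geq(c-o(1))|V_{i}|.
\end{equation}

Now put $R=u-(1-B_{i})^{1/2}Y$ and $R'=u'-(1-B_{i})^{1/2}Y$. These vectors have the same law, and $x=\frac12(R-R')$. Moreover
\[R=B_{i}u-(B_{i}(1-B_{i}))^{1/2}\gamma\]
has covariance matrix $B_{i}$. Let $a\colon\Gamma\to\RR$ be finitely supported. The quantity
\[\sum_{v}\Big(\sum_{g}a_{g}R(v\cdot g)\Big)^{2}\]
is a quadratic form of bounded operator norm in the coordinates of $u$ and $\gamma$. These are independent, centered and have bounded fourth moments, so its variance is $O(|V_{i}|)$. By Lemma \ref{L:matrices}, after division by $|V_{i}|$ it converges in probability to $\ip{Ba,a}$. The same is true for $R'$. By the triangle inequality, for every $\delta>0$ we have
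\[\frac1{|V_{i}|}\sum_{v}\Big(\sum_{g}a_{g}x(v\cdot g)\Big)^{2}\leq\ip{Ba,a}+\delta\]
with probability tending to one.

Let $\mathcal K$ be the compact set of invariant measures on $\{-1,0,1\}^{\Gamma}$ for which $\EE(\sum_{g}a_{g}X_{g})^{2}\leq\ip{Ba,a}$ for all finitely supported $a$. Every element of $\mathcal K$ is dominated by $C$. The measures $P_{x}$ are asymptotically invariant. So by compactness, every neighborhood of $\mathcal K$ contains $P_{x}$ with probability tending to one.

Suppose that every $\mu\in\mathcal K$ has entropy less than $c$. Covering $\mathcal K$ by finitely many open sets, we find a neighborhood $\mathcal O$ of $\mathcal K$ and a number $c'\in(0,c)$ such that, for large $i$, at most $e^{c'|V_{i}|}$ configurations have empirical measure in $\mathcal O$. Then $H(x)\leq(c'+o(1))|V_{i}|$, which contradicts (\ref{E:manymodels}). So some $\mu\in\mathcal K$ has entropy at least $c>0$.
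\end{proof}

Theorem \ref{T:tree} determines the measure class of the spectral measure of a discrete factor of iid, but it does not describe all possible densities. The processes constructed above come from a global choice on $V_{i}$, and we do not know whether they can be replaced by factors of iid. In particular, we leave open whether every $w\in L^{1}(\nu)$ with $\int\log w\,d\nu>-\infty$ dominates a multiple of the spectral density of a nonconstant discrete factor of iid on $T_{d}$.

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, The virtual Haken conjecture, with an appendix by I. Agol, D. Groves and J. Manning, \emph{Doc. Math.} 18 (2013).

\bibitem{Arv} W. Arveson, Analyticity in operator algebras, \emph{Amer. J. Math.} 89 (1967).

\bibitem{Aus} T. Austin, Entropy and determinants for unitary representations, arXiv:2412.13751.

\bibitem{BS} \'A. Backhausz and B. Szegedy, On the almost eigenvectors of random regular graphs, \emph{Ann. Probab.} 47 (2019).

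\bibitem{BV} \'A. Backhausz and B. Vir\'ag, Spectral measures of factor of i.i.d.\ processes on vertex-transitive graphs, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 53 (2017), 2260--2278.

\bibitem{Bau} G. Baumslag, On generalised free products, \emph{Math. Z.} 78 (1962).

\bibitem{Beck} J. Beck, Roth's estimate of the discrepancy of integer sequences is nearly sharp, \emph{Combinatorica} 1 (1981).

\bibitem{BSW} A. Borichev, M. Sodin and B. Weiss, Spectra of stationary processes on $\ZZ$, arXiv:1701.03407.

\bibitem{Bow} L. Bowen, Measure conjugacy invariants for actions of countable sofic groups, \emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem{Bri} R. Brice\~no, Kieffer--Pinsker type formulas for Gibbs measures on sofic groups, arXiv:2108.06053.

\bibitem{Byl} M. Byl\'ehn, Hyperuniformity in regular trees, arXiv:2409.10998.

\bibitem{CT} T. Cover and J. Thomas, \emph{Elements of Information Theory}, 2nd ed., Wiley, 2006.

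\bibitem{DK} G. Duchamp and D. Krob, The lower central series of the free partially commutative group, \emph{Semigroup Forum} 45 (1992).

\bibitem{HW1} F. Haglund and D. Wise, Special cube complexes, \emph{Geom. Funct. Anal.} 17 (2008).

\bibitem{HW2} F. Haglund and D. Wise, Coxeter groups are virtually special, \emph{Adv. Math.} 224 (2010).

\bibitem{Hay} B. Hayes, Polish models and sofic entropy, \emph{J. Inst. Math. Jussieu} 17 (2018).

\bibitem{HL} H. Helson and D. Lowdenslager, Prediction theory and Fourier series in several variables, \emph{Acta Math.} 99 (1958).

\bibitem{JL} A. Jaikin-Zapirain and D. L\'opez-\'Alvarez, The strong Atiyah and L\"uck approximation conjectures for one-relator groups, \emph{Math. Ann.} 376 (2020).

\bibitem{KV} V. Kaimanovich and A. Vershik, Random walks on discrete groups: boundary and entropy, \emph{Ann. Probab.} 11 (1983).

\bibitem{Kerr} D. Kerr, Bernoulli actions of sofic groups have completely positive entropy, \emph{Israel J. Math.} 202 (2014).

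\bibitem{Lab} L. Labuschagne, A noncommutative Szeg\H{o} theorem for subdiagonal subalgebras of von Neumann algebras, \emph{Proc. Amer. Math. Soc.} 133 (2005).

\bibitem{Lin} P. Linnell, Division rings and group von Neumann algebras, \emph{Forum Math.} 5 (1993).

\bibitem{Luck} W. L\"uck, \emph{$L^{2}$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer, 2002.

\bibitem{Sew} B. Seward, The Koopman representation and positive Rokhlin entropy, \emph{Int. Math. Res. Not.} (2023).

\bibitem{WM} N. Wiener and P. Masani, The prediction theory of multivariate stochastic processes, I, \emph{Acta Math.} 98 (1957); II, \emph{Acta Math.} 99 (1958).

\end{thebibliography}

\end{document}
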